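\documentclass[11pt]{article}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cU}{\mathcal U}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{\textbf{Infinitely Many Einstein Metrics on the Lie Group \(SU(3)\)}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the compact simple Lie group \(SU(3)\) carries infinitely many
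pairwise non-homothetic Einstein metrics. They are inhomogeneous, and they are
invariant under the cohomogeneity-one action \(g\cdot h=ghg^{T}\), whose
principal orbit is the Aloff--Wallach space \(SU(3)/SO(2)\).

We shoot from both singular orbits and compare the two solutions on the orbit
of maximal volume. When the singular orbits are small, each solution follows a
Ricci-flat threshold metric, asymptotic to a cone with one oscillating mode.
A winding number in a two-parameter family produces these thresholds, and a
symplectic identity shows that thresholds without oscillation contribute
nothing to that number. The oscillations coming from the two ends wind in
opposite directions and meet at infinitely many scales. The resulting metrics
converge to a singular sine cone, and their maximal curvatures grow like a
geometric progression.
\end{abstract}

\section{Introduction}

Compact simple Lie groups are among the oldest sources of Einstein metrics.
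Each carries a bi-invariant one, and in rank at least two there are further
left-invariant ones \cite{Jensen,DZ}. On \(SU(3)\) two Einstein metrics are
known up to homothety, the bi-invariant metric and Jensen's; see \cite{GLP}.
The left-invariant Einstein metrics on a fixed group are conjectured to be
finite in number up to homothety \cite{BWZ}. Can a compact simple Lie group,
regarded only as a smooth manifold, carry infinitely many Einstein metrics?
To our knowledge this question has been open. We answer it affirmatively.

Let \(SU(3)\) act on itself by \(g\cdot h=ghg^{T}\). The orbit space is an
interval. The principal orbits are copies of \(SU(3)/SO(2)\), and the singular
orbits are the Wu manifold \(SU(3)/SO(3)\) and the sphere \(S^5=SU(3)/SU(2)\).

\begin{theorem}[Main theorem]\label{thm:main}
The manifold \(SU(3)\) admits infinitely many pairwise non-homothetic
inhomogeneous Einstein metrics.

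More precisely, there are constants \(\omega,C>0\) and, for every sufficiently
large integer \(j\), a smooth metric \(g_j\) which is invariant under the above
action and satisfies
\[
 \Ric(g_j)=7g_j,\qquad
 C^{-1}e^{2\pi j/\omega}\le\max|\Rm(g_j)|\le Ce^{2\pi j/\omega}.
\]
There is a homogeneous Einstein metric \(\bar g\) on \(SU(3)/SO(2)\) such that
\[
 g_j\longrightarrow dt^2+\sin^2t\,\bar g
\]
smoothly on compact subsets of \((0,\pi)\times SU(3)/SO(2)\). The metrics
\(e^{2\pi j/\omega}g_j\), based at either singular orbit, subconverge smoothly
to complete Ricci-flat metrics asymptotic to the cone \(dt^2+t^2\bar g\).
\end{theorem}

The metric \(\bar g\) is determined in Lemma~\ref{lem:cones}. The number
\(\omega\) is the frequency with which Ricci-flat metrics oscillate around its
cone.

\subsection{The boundary-value problem and the mechanism}

The metrics we consider are given by four functions on the orbit interval.
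Each singular orbit emits a three-parameter family of Einstein solutions. One
parameter is the scale \(b\) of the orbit and two describe the shape of the
solution. We follow both families to the orbit of maximal volume, where six
matching conditions remain.

The key idea comes from Siffert's construction of infinitely many
\(SU(3)\)-invariant Einstein metrics on \(S^7\) \cite{Siffert}. As \(b\to0\),
the rescaled solutions become Ricci-flat. For special threshold values of the
shape parameters they converge to a cone which is a saddle of the dynamics. A
complex mode of this cone makes the closing error oscillate in \(\log b\),
while the shape parameters control the remaining errors.

Three features of \cite{Siffert} are absent here. First, there is one shape
parameter in that paper, so the threshold is an endpoint of an interval. We
have two, and we find the thresholds by a winding number. Second, the metrics
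on \(S^7\) have a reflection symmetry, whereas our two singular orbits are
different. Third, a Weyl involution fixing the cone shows in \cite{Siffert}
that the threshold really oscillates. The corresponding involution moves our
cone, and the thresholds are not explicit.

The main new step replaces this use of symmetry. The reduced Ricci-flat flow
is a damped Hamiltonian system, and the solutions leaving a smooth singular
orbit satisfy a symplectic orthogonality relation. We deduce that thresholds
with zero oscillating amplitude have local degree zero. The topological
argument which produces thresholds therefore produces oscillating ones, and no
transversality has to be checked.

\paragraph{Earlier work.}
Oscillation around a Ricci-flat cone was first used by B\"ohm
\cite{Bohm}, who found infinite sequences of Einstein metrics on
\(S^5,\dots,S^9\) and on certain products. Further sequences on products of
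spheres appear in \cite{SiffertProducts}. Matching two families on the orbit of
maximal volume is also central in the work of Foscolo--Haskins \cite{FH} and
Nienhaus--Wink \cite{NW}. The latter count intersections of two oppositely
winding curves, as we do in Section~\ref{sec:closing}. Other recent
inhomogeneous examples live on spheres \cite{Wang} and on complex projective
spaces \cite{CR}. None of these constructions applies to \(SU(3)\).

The group diagram we use is discussed in \cite{Gambioli}. The metric \(\bar g\)
belongs to Nikonorov's classification of homogeneous Einstein seven-manifolds
\cite{Nikonorov}; we rederive what we need. Our monotone quantity is a version
of the Lyapunov function in \cite{Bohm,Bohm99}. Its use is modeled on the
mountain-pass arguments for the scalar curvature in \cite{BWZ}. The passage
near the cone is treated by Shilnikov's boundary-value method
\cite{Shilnikov}. The proof uses no numerical integration. Its only arithmetic
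input is an enclosure of one root of a quartic polynomial.

\paragraph{Organization of the paper.}
Section~2 sets up the equations, the detector and the singular data. Section~3
computes a winding number for the Ricci-flat family at each singular orbit.
Section~4 finds the modes of the limiting cone and turns the winding number
into a local degree. Section~5 proves that the oscillation does not vanish,
and Section~6 carries it to the orbit of maximal volume. Section~7 closes the
metrics, and Section~8 describes their geometry.

\section{The invariant Einstein problem}

\subsection{Metric and orbit curvature}

Let \(J\in\mathfrak{so}(3)\) generate the rotations in the first two
coordinates. The geodesic \(\exp(\phi J)\), \(0\le\phi\le\pi/2\), is normal to
the orbits. Separating it into its symmetric and skew parts shows that the
isotropy group is \(SO(3)\) at \(\phi=0\), the upper left \(SU(2)\) at
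\(\phi=\pi/2\), and \(SO(2)=\exp(\R J)\) in between. Hence
\begin{equation}\label{eq:caps}
 SU(3)=\bigl(SU(3)\times_{SO(3)}D^3\bigr)\cup
       \bigl(SU(3)\times_{SU(2)}D^3\bigr).
\end{equation}
We call these disk bundles the \emph{cap} \(-\) and the \emph{cap} \(+\).
Complex conjugation fixes the geodesic and normalizes the action. We require
it to be an isometry as well.

Let \(Q(A_1,A_2)=-6\operatorname{tr}(A_1A_2)\). The orthogonal complement of
\(\R J\) in \(\mathfrak{su}(3)\) is the sum of four subspaces:
\begin{itemize}
\item \(\fm_0=\R\,i\operatorname{diag}(1,1,-2)\);
\item \(\fm_1\) and \(\fm_2\), the real and the purely imaginary matrices
supported in the entries \(13,23,31,32\);
\item \(\fm_3\), the purely imaginary traceless matrices in the upper left block.
\end{itemize}
Their dimensions are \((d_0,d_1,d_2,d_3)=(1,2,2,2)\), their \(SO(2)\)-weights
are \(0,1,1,2\), and conjugation acts on them by \(-1,1,-1,-1\). They are thus
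inequivalent and nontrivial, so the invariant metrics are
\[
 g=dt^2+\sum_{i=0}^3x_i(t)\,Q|_{\fm_i},
\]
and their Ricci tensors are diagonal. The nonzero structure constants are
\([012]=\frac12\) and \([123]=\frac13\). By the standard formulas \cite{PS}, the
scalar curvature of an orbit is
\begin{equation}\label{eq:S}
\begin{split}
 S={}&\frac1{2x_0}+\frac1{x_1}+\frac1{x_2}+\frac1{x_3}
 -\frac14\Bigl(\frac{x_0}{x_1x_2}+\frac{x_1}{x_0x_2}+\frac{x_2}{x_0x_1}\Bigr)\\
 &-\frac16\Bigl(\frac{x_3}{x_1x_2}+\frac{x_1}{x_2x_3}+\frac{x_2}{x_1x_3}\Bigr),
\end{split}
\end{equation}
and its Ricci eigenvalues are given by \(d_ir_i=-x_i\,\partial S/\partial x_i\).
The function \(S\) is symmetric in \(x_1\) and \(x_2\). It is convenient to write
\[
 x_1=me^{-\theta},\quad x_2=me^{\theta},\quad x_0=mA,\quad x_3=mB,\quad
 \bar r=\tfrac12(r_1+r_2).
\]
Then
\begin{equation}\label{eq:ricci}
\begin{aligned}
 mr_0&=\frac A4-\frac{\sinh^2\theta}{A},&
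 m\bar r&=\frac{\cosh\theta}2-\frac A8-\frac B{12},\\
 mr_3&=\frac B{12}+\frac{1-\sinh^2\theta}{3B},\quad&
 m(r_2-r_1)&=\sinh\theta\Bigl[\Bigl(\frac1A+\frac2{3B}\Bigr)\cosh\theta-1\Bigr],
\end{aligned}
\end{equation}
and \(S=r_0+4\bar r+2r_3\).

\subsection{Einstein equations and the closing detector}

A dot denotes \(d/dt\). Set
\[
 V=x_0^{1/2}x_1x_2x_3,\quad H=\frac{\dot V}V,\quad
 |L|^2=\sum d_i\Bigl(\frac{\dot x_i}{2x_i}\Bigr)^2,\quad
 \Box f=\ddot f+H\dot f.
\]
The equation \(\Ric(g)=7\Lambda g\) is equivalent to
\begin{equation}\label{eq:einstein}
 \Box\log x_i=2r_i-14\Lambda,\qquad H^2-|L|^2=S-42\Lambda;
\end{equation}
see \cite{EW}. These equations imply \(\dot H=-|L|^2-7\Lambda\).

We now separate size from shape. Let \(R=V^{1/7}\) and
\(y_i=\frac12\log x_i-\log R\). The vector \(y\) lies in
\(\mathbb E=\{\sum d_iy_i=0\}\), which we equip with the norm
\(|y|^2=\sum d_iy_i^2\). Define the scale-invariant quantities
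\[
 s(y)=\frac{R^2S}{42}=\frac{(AB^2)^{1/7}\,mS}{42},\qquad
 p=R\dot y,\qquad N=s(y)+\frac{|p|^2}{42}.
\]
Since \(R^2r_i=6s-21(\nabla s)_i\), the critical points of \(s\) are the
Einstein metrics on the orbit.

The constraint in \eqref{eq:einstein} says that \(\dot R^2=N-\Lambda R^2\).
Where \(N>0\), put \(k=\dot R/\sqrt N\) and \(d\eta=\sqrt N\,dt/R\). With a prime
denoting \(d/d\eta\), the equations become
\begin{equation}\label{eq:reduced}
 y'=\frac p{\sqrt N},\qquad
 p'=-6kp-\frac{21\nabla s}{\sqrt N},\qquad
 k'=-(1-k^2)\Bigl(1+\frac{|p|^2}{7N}\Bigr),
\end{equation}
together with \(\Lambda R^2=N(1-k^2)\).

Take one solution with \(\Lambda=1\) from each cap, and suppose that both reach
\(k=0\), with states \((y_\pm,p_\pm)\). Our detector is
\begin{equation}\label{eq:detector}
 \mathcal F=(y_--y_+,\ p_-+p_+)\in\mathbb E\times\mathbb E.
\end{equation}
If \(\mathcal F=0\), then both solutions have the same \(R=\sqrt N\) and
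\(\dot R=0\) there. Their Cauchy data therefore agree after one time direction
is reversed. By uniqueness for \eqref{eq:einstein}, they form a smooth Einstein
metric on the manifold \eqref{eq:caps}.

\subsection{Singular data}

At the cap \(-\) we use \(u=\log(x_0/x_2)\) and \(w=\log(x_3/x_2)\). They satisfy
\begin{equation}\label{eq:uw}
\begin{aligned}
 \Box u&=\frac{\frac32\sinh u+\frac13\sinh w}{x_1}+\frac{e^{-u}-1}{x_2}
   +\frac{x_1}{x_2^2}\Bigl(\frac{e^{-w}}6-\frac{e^{-u}}4\Bigr),\\
 \Box w&=\frac{\frac12\sinh u+\frac23\sinh w}{x_1}+\frac{e^{-w}-1}{x_2}
   +\frac{x_1e^{-u}}{4x_2^2}.
\end{aligned}
\end{equation}

\begin{lemma}[Singular germs]\label{lem:germs}
Let \(\varepsilon>0\), \(\Lambda\in\R\) and \(c=(c_1,c_2)\in\R^2\), with
\(c_2>0\) for the cap \(+\). There are smooth Einstein metrics near the two
singular orbits with
\begin{align*}
 (-)\qquad&x_1=\tfrac1{12}t^2+O(t^4),\quad x_2(0)=\varepsilon^{-1},\quad
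 u=c_1t^2+O(t^4),\quad 3u+w=c_2t^4+O(t^6),\\
 (+)\qquad&x_3=\tfrac13t^2+O(t^4),\quad m(0)=\varepsilon^{-1},\quad
 \theta=c_1t+O(t^3),\quad A(0)=c_2.
\end{align*}
In case \((-)\), the functions \(x_1,u,w,x_2/x_2(0)\) are analytic in
\((t,c,\Lambda,\varepsilon)\), including at \(\varepsilon=0\). In case \((+)\),
the functions \(x_3,\theta,x_0/x_0(0),m/m(0)\) are analytic in
\((t,c_1,\Lambda)\) and in the three numbers \(1/m(0)\), \(1/x_0(0)\),
\(x_0(0)/m(0)^2\), including where these vanish.
\end{lemma}

\begin{proof}
In case \((-)\) take the unknowns \(u\), \(w\), \(\log(x_2/x_2(0))\) and
\(\log(12x_1/t^2)\), all vanishing at \(t=0\). The second-order equations in
\eqref{eq:einstein} form a regular singular system whose coefficients are
polynomial in \(\varepsilon\) and \(\Lambda\). Its linear part is block
triangular, with indicial polynomials
\[
 n(n+1)-6,\qquad n(n+1)-20,\qquad n(n+1),\qquad (n+1)(n+2).
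\]
The first two belong to the directions \((u,w)=(1,-3)\) and \((2,1)\). An even
power series solution is thus determined recursively, except at the orders
\(n=2\) and \(n=4\). At order two, \eqref{eq:uw} has no source term, and it gives
\(3u+w=O(t^4)\). At order four, \eqref{eq:uw} then gives
\[
 \Box(3u+w)=20t^{-2}(3u+w)+O(t^4),
\]
so there is again no source term. The two free coefficients are \(c_1,c_2\).

In case \((+)\) take \(\theta\), \(\log(x_0/x_0(0))\), \(\log(m/m(0))\) and
\(\log(3x_3/t^2)\). By \eqref{eq:ricci} the coefficients are polynomial in the
stated parameters. The indicial polynomials are \(n(n+1)-2\), \(n(n+1)\) twice,
and \((n+1)(n+2)\). The only free coefficient is \(\dot\theta(0)\). The symmetry
\((t,\theta)\mapsto(-t,-\theta)\) makes \(\theta\) odd and the other unknowns
even.

In both cases, subtract the Taylor polynomial of degree four and divide by
\(t^4\). The result is a holomorphic system \(t\dot Y=F(t,Y)\) with \(F(0,0)=0\),
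for which \(D_YF(0,0)\) has no positive eigenvalue. By the Briot--Bouquet
theorem it has a unique holomorphic solution vanishing at \(0\), and this
solution is holomorphic in the parameters. The defect \(\mathcal C\) of the
constraint satisfies \((V^2\mathcal C)^{\displaystyle\cdot}=0\) and
\(V^2\mathcal C=O(t^2)\), so it vanishes.

It remains to check smoothness, for which we use \cite[Section~1]{EW}. The
collapsing coefficient must be even with the stated leading term. In addition,
the component of the tangential metric in a summand of spin \(n\) must be
\(t^n\) times an even function. For \(SO(3)\) the spins are \(0,2,4\), and the
component of spin four is proportional to \(3x_0-4x_2+x_3=O(t^4)\). For
\(SU(2)\), the functions \(x_0\) and \(x_1+x_2\) have spin zero and \(x_2-x_1\)
has spin one. All these conditions hold.
\end{proof}

\section{The Ricci-flat thresholds}

In this section \(\Lambda=0\). As long as \(H>0\), we have \(k=1\) and
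\(N=\dot R^2\), and we may take \(\eta=\log R\). The first two equations in
\eqref{eq:reduced} then define an analytic vector field \(X\) on \(\{N>0\}\).
Along it,
\begin{equation}\label{eq:N}
 N'=-\tfrac27|p|^2,\qquad s(y)\le N.
\end{equation}
By analyticity, \(N\) decreases strictly on every nonconstant trajectory. It
tends to \(+\infty\) at a singular orbit.

We stop each trajectory when \(N\) reaches a small positive level. Those which
never stop are the thresholds. We first determine their possible limits, and
then show by a winding number that thresholds exist.

\subsection{The possible limits}

\begin{lemma}\label{lem:cones}
The function \(s\) has exactly two critical points \(P\) and \(\bar P\). They are
exchanged by \(x_1\leftrightarrow x_2\) and have \(\theta\ne0\) and \(A>B>2\).
Let \(x_1<x_2\) at \(P\), and scale so that \(x_1+x_2=1\). Then, with
\(\lambda\) denoting the Einstein constant,
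\begin{equation}\label{eq:bounds}
 x_0>0.8467,\qquad x_2>0.8383,\qquad x_3>0.8139,\qquad \lambda>0.563.
\end{equation}
\end{lemma}

\begin{proof}
If \(\theta=0\), the equations \(r_0=\bar r=r_3\) reduce to \(5B^2-12B+12=0\),
which has no real root. Suppose \(\theta\neq0\) and \(x_1+x_2=1\). Then
\(r_1=r_2\) means
\[
 x_3=\frac{2x_0}{3(2x_0-1)}.
\]
Put \(\rho=m^2\bar r=\frac14-\frac18x_0-\frac1{12}x_3\). The equations
\(r_0=\bar r\) and \(r_3=\bar r\) become
\[
 m^2=x_0\rho+\tfrac14(1-x_0^2),\qquad m^2=\tfrac32x_3\rho+\tfrac18(1-x_3^2).
\]
Equating the right sides gives
\[
 q(x_0):=108x_0^4-190x_0^3+96x_0^2-9=0.
\]
The derivative \(q'(x)=6x(72x^2-95x+32)\) is positive for \(x>0\), and
\(q(0.8467)<0<q(0.8468)\). So there is exactly one positive root. For it we
obtain, in turn,
\[
 0.8139<x_3<0.8141,\qquad 0.0763<\rho<0.07634,\qquad 0.1353<m^2<0.1355.
\]
Since \(0<m^2<\frac14\), the roots \(x_1,x_2\) of \(x^2-x+m^2\) are positive and
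distinct. The remaining bounds follow from \(2x_2=1+\sqrt{1-4m^2}\),
\(\lambda=\rho/m^2\), \(A=x_0/m\) and \(B=x_3/m\).
\end{proof}

Note that \(s(P)=s(\bar P)>0\). Fix once and for all a number \(s_0\) with
\[
 0<s_0<\min\{s(P),\tfrac1{252}\}.
\]

\begin{lemma}\label{lem:converge}
A trajectory of \(X\) on which \(N>s_0\) throughout its forward interval of
existence is global and converges to \((P,0)\) or \((\bar P,0)\).
\end{lemma}

\begin{proof}
By \eqref{eq:N}, \(\int|p|^2d\eta<\infty\). Hence \(y\) is bounded on bounded
intervals, and so is \(|p|^2=42(N-s)\). The trajectory is therefore global.
Moreover \(N\to N_\infty>0\), and the oscillation of \(y\) on \([\eta,\eta+1]\)
tends to zero.

Fix a nonnegative bump function on \([0,1]\). Let \(\langle\cdot\rangle\) be the
average over \([\eta,\eta+1]\) with weight \(N^{-1/2}\) times the translated
bump. Integrating the equation for \(p'\) against the bump gives
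\(\langle\nabla s\rangle\to0\). Also \(\langle s\rangle\to N_\infty\). Thus
\begin{equation}\label{eq:averages}
 \bigl\langle(AB^2)^{1/7}mr_i\bigr\rangle\longrightarrow6N_\infty>0
 \qquad(i=0,1,2,3).
\end{equation}
We claim that \(y\) is bounded. On each averaging interval, \(A\), \(B\) and
\(\cosh\theta\) vary only by factors \(1+o(1)\). So \eqref{eq:averages} for
\(\bar r\) gives \(A,B\le C\cosh\theta\).

Suppose that \(|\theta|\to\infty\) along a sequence of times, and put
\(\hat A=A/\cosh\theta\) and \(\hat B=B/\cosh\theta\). Positivity in
\eqref{eq:averages} for \(r_0\) and \(r_3\) gives \(\hat A,\hat B\ge2-o(1)\).
Hence \((AB^2)^{1/7}\cosh\theta\to\infty\). Dividing \eqref{eq:averages} by this
quantity yields
\[
 \frac{\hat A}4-\frac1{\hat A}\to0,\qquad
 \frac{\hat B}{12}-\frac1{3\hat B}\to0,\qquad
 \frac12-\frac{\hat A}8-\frac{\hat B}{12}\to0.
\]
The first two limits force \(\hat A,\hat B\to2\), which contradicts the third.
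So \(\theta\) is bounded, and \(A\) and \(B\) are bounded above. Since
\(mr_0\le A/4\), \eqref{eq:averages} also gives a positive lower bound for
\(A^8B^2\). This proves the claim.

The trajectory is now precompact. By \eqref{eq:N}, its limit set is a connected
set of equilibria, and Lemma~\ref{lem:cones} applies.
\end{proof}

\subsection{Producing incomplete solutions}

Large shape parameters are described, after rescaling, by the limiting cases in
Lemma~\ref{lem:germs}. In these cases \(V\) is defined up to a constant factor,
and \(\dot H=-|L|^2\) holds by continuity. At the cap \(+\) we write
\(E=x_0/m^2\), which remains meaningful in the limit.

\begin{lemma}\label{lem:incomplete}
In each of the following limiting problems, \(H\) becomes negative while the
solution is still regular.
\begin{enumerate}
\item[\rm(a)] The cap \(-\) with \(\varepsilon=0\) and \(c\neq0\). In this case
also \((u,w)\ne0\) for all \(t>0\).
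\item[\rm(b)] The cap \(+\) with \(1/m(0)=1/x_0(0)=0\), where
\(c_1,E(0)\ge0\) are not both zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that \(H\ge0\) as long as the solution exists. Then \(|L|^2\) is
integrable away from \(t=0\). The logarithms of the normalized coefficients are
therefore bounded on finite intervals, and so are their derivatives, by
\eqref{eq:einstein}. Hence the solution is global. We derive a contradiction in
each case.

(a) Here \(r_0+2r_2+2r_3=0\), so \(V\) is a constant multiple of \(x_1\). The
equations become
\begin{gather*}
 \ddot x_1=1-\tfrac12\cosh u-\tfrac13\cosh w,\\
 (x_1\dot u)^{\displaystyle\cdot}=\tfrac32\sinh u+\tfrac13\sinh w,\qquad
 (x_1\dot w)^{\displaystyle\cdot}=\tfrac12\sinh u+\tfrac23\sinh w.
\end{gather*}
Thus \(x_1\le t^2/12\), and \(M=\max\{|u|,|w|\}\) satisfies
\((x_1\dot M)^{\displaystyle\cdot}\ge\frac16\sinh M\) in the sense of
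distributions. As \(c\ne0\), the function \(M\) is positive for small \(t>0\).
It is therefore increasing as long as the solution exists, whatever the sign of
\(H\). On a global solution, \(x_1\dot M\) grows at least linearly, so
\(t\dot M\) is eventually bounded below by a positive constant. Hence
\(M\to\infty\) and \(\ddot x_1\to-\infty\), contradicting \(H\ge0\).

(b) Here \(r_0=E/4\) and \(\bar r=-E/8\), so \(\Box\log E=E\) if \(E(0)>0\). In
that case \(E\) increases. Since \(V^{1/7}\) is concave,
\(\int_0^tV\ge tV(t)/8\), and hence \(\dot E/E\ge E(0)t/8\). This contradicts
the integrability of \(|L|^2\).

If \(E(0)=0\), then \(V\) is a constant multiple of \(x_3\), and
\[
 \ddot x_3=\tfrac23(1-\sinh^2\theta),\qquad
 (x_3\dot\theta)^{\displaystyle\cdot}=\tfrac13\sinh2\theta,\qquad
 \dot\theta(0)>0.
\]
As in (a), \(\theta\to\infty\) and \(\ddot x_3\to-\infty\).
\end{proof}

\subsection{The winding number}

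Fix a cap and a value of \(\varepsilon\). A parameter \(c\) \emph{stops} if its
trajectory reaches \(N=s_0\). Let \(\Sigma(c)\in\mathbb E\) be the value of \(y\)
at that time. Because \(N\) decreases strictly, stopping is an open condition
and \(\Sigma\) is continuous. By \eqref{eq:N}, \(s(\Sigma(c))\le s_0\). A
solution on which \(H\) reaches zero must stop before it does so.

\begin{proposition}[Threshold selection]\label{prop:winding}
For each cap there are \(\varepsilon>0\), a compact disk \(D\) of parameters,
and a continuous map \(\Theta:\mathbb E\to\R^2\) without zeros on
\(\{s\le s_0\}\), with the following property. Every \(c\in\partial D\) stops,
and \(\Theta\circ\Sigma\) has winding number \(\pm1\) along \(\partial D\).
\end{proposition}

\begin{proof}
\emph{The cap \(-\).}
Put \(\hat x=\max\{x_1,x_2\}\) and
\(\Theta=(\log(x_0/\hat x),\log(x_3/\hat x))\). At a zero of \(\Theta\), scale so
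that \(\hat x=1\) and let \(x=\min\{x_1,x_2\}\le1\). Then
\[
 42s=x^{2/7}\Bigl(\frac52+\frac1{6x}-\frac{5x}{12}\Bigr)\ge\frac16>42s_0.
\]

Let \(D\) be the closed unit disk. Choose \(t_0>0\) such that all solutions with
\(\varepsilon=0\) and \(c\in D\) exist and have \(H>0\) on \((0,t_0]\). By
Lemma~\ref{lem:incomplete}(a), the map \(c\mapsto(u,w)(t_0)\) vanishes only at
\(c=0\). Its differential there is
\(c\mapsto c_1t_0^2(1,-3)+\frac17c_2t_0^4(2,1)\), which is invertible. So its
winding number along \(\partial D\) is \(\pm1\).

Now take \(\varepsilon>0\) small. By Lemma~\ref{lem:incomplete}(a) and
compactness, every solution with \(c\in\partial D\) reaches \(H=0\). From
\(t_0\) until then it satisfies \(x_1<x_2\) and \(\Theta=(u,w)\ne0\). At \(t_0\)
the value of \(N\) is of order \(\varepsilon^{-5/7}\), so the solution stops
after \(t_0\). Moving the time of evaluation from \(t_0\) to the stopping time
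preserves the winding number.

\emph{The cap \(+\).}
Take \(\varepsilon=1\) and
\[
 \Theta=(\Theta_1,\Theta_2)
 =\bigl(2|\sinh\theta|-B,\ A-\max\{2\cosh\theta,B\}\bigr).
\]
Let \(\Gamma=\{\Theta_1\le0,\ \Theta_2=0\}\). On \(\Gamma\cap\{B\le1\}\) we have
\(A=2\cosh\theta\) and \(|\sinh\theta|\le\frac12\). By \eqref{eq:ricci},
\(mS\ge1/(2B)\) there, and hence
\begin{equation}\label{eq:Gamma}
 42s\ge\tfrac12\qquad\text{on }\Gamma\cap\{B\le1\}.
\end{equation}
At a zero of \(\Theta\) with \(B\ge1\), we have
\(mS\ge\cosh\theta-\frac23|\sinh\theta|\ge\frac13\) and \(AB^2\geq1\). Thus
\(\Theta\) has no zeros on \(\{s\le s_0\}\).

For large \(K\), let \(D\) be bounded by the lines \(c_1=0\) and
\(c_2=\frac13\) and by the arc
\[
 c=\bigl(K\cos\phi,\ \tfrac13+K^2\sin\phi\bigr),\qquad0\le\phi\le\pi/2.
\]
We treat the three sides in turn.

On the side \(c_1=0\) we have \(\theta\equiv0\). These parameters stop, by
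Lemmas~\ref{lem:cones} and~\ref{lem:converge}, and \(\Theta_1<0\) for them.

On the side \(c_2=\frac13\), consider \(\Phi=\min\{\log A,\log(A/B)\}\). From
\eqref{eq:ricci},
\begin{align*}
 m\,\Box\log A&=\frac{3A}4+\frac B6-\cosh\theta-\frac{2\sinh^2\theta}A<0
   &&\text{if }A,B\le1,\\
 \frac m2\,\Box\log\frac AB&=\frac A4-\frac B{12}-\frac1{3B}
   -\Bigl(\frac1A-\frac1{3B}\Bigr)\sinh^2\theta<0&&\text{if }A\le B/3.
\end{align*}
At a corner of a minimum the derivative jumps downwards. Hence \(V\dot\Phi\)
decreases from its initial value \(0\) for small \(t\), and continues to
decrease while \(\Phi\le\log\frac13\). It follows that
\(A\le\frac13\max\{1,B\}\) for all \(t\). This excludes convergence to \(P\) or
\(\bar P\). So these parameters stop, and \(\Theta_2<0\) for them.

On the arc, multiply the metric by \(K^2\). The data become
\[
 \dot\theta(0)=\cos\phi,\quad E(0)=\sin\phi+\frac1{3K^2},\quad
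 \frac1{m(0)}=\frac1{K^2},\quad\frac1{x_0(0)}\le\frac3{K^2}.
\]
By Lemma~\ref{lem:incomplete}(b) and compactness, for large \(K\) these
solutions reach \(H=0\), and \(B=x_3/m=O(K^{-2})\) until then. They therefore
stop, and \(\Sigma(c)\notin\Gamma\) by \eqref{eq:Gamma}. At the endpoint
\(\phi=\pi/2\) we have \(\theta\equiv0\), and \(A=mE\) is of order \(K^2\). So
\(\Theta_2>0\) there.

Along the first side, \(\Theta\circ\Sigma\) passes from the lower to the upper
half-plane within the left half-plane. Along the other two sides it avoids the
negative horizontal axis. Its winding number is thus \(\pm1\).
\end{proof}

From now on \(\varepsilon\) and \(D\) are fixed for each cap. The \emph{threshold
set} \(Z\) consists of the parameters in \(D\) which do not stop. It is a
nonempty compact subset of the interior of \(D\). By
Lemma~\ref{lem:converge}, it splits as \(Z_P\cup Z_{\bar P}\) according to the
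limit of the trajectory.

\section{From the limiting cone to its responses}

The cone over \(P\) has two growing modes, which the two shape parameters must
cancel, and one oscillating mode. We identify these modes and then use
Proposition~\ref{prop:winding} to show that the cancellation is stable.
Everything said about \(P\) holds for \(\bar P\) by symmetry.

\subsection{The oscillating and nonoscillating modes}

Along the solution \((y,p)=(P,0)\) of \eqref{eq:reduced}, the linearized
equation is
\begin{equation}\label{eq:linear}
 Y''+6kY'=\mathcal MY,\qquad
 \mathcal M=-\frac{21}{s(P)}\operatorname{Hess}s(P).
\end{equation}

\begin{lemma}\label{lem:spectrum}
The eigenvalues of \(\mathcal M\) satisfy \(\mu_0<-9\) and \(\mu_1,\mu_2>0\).
\end{lemma}

\begin{proof}
Let \(S''\) be the Hessian of \(S\) in the variables \(\log x_i\), and let
\(e_0,\dots,e_3\) be the standard basis of \(\R^4\). For \(v\in\R^4\), put
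\(\bar v=\frac17\sum d_iv_i\) and \(v^\circ=v-\bar v(1,1,1,1)\in\mathbb E\).
Since \(S\) is homogeneous of degree \(-1\) and all \(r_i\) equal \(\lambda\),
\[
 \langle\mathcal Mv^\circ,v^\circ\rangle
 =-\frac{12}\lambda\bigl(S''(v,v)-7\lambda\bar v^2\bigr).
\]
On the span of \(e_0\) and \(e_3\), the form \(mS''\) is diagonal, with entries
\[
 -\frac A4-\frac{\sinh^2\theta}A\qquad\text{and}\qquad
 -\frac B6+\frac{2(1-\sinh^2\theta)}{3B}.
\]
Both are negative, because \(B>2\). So \(\mathcal M\) is positive on a plane.

Next take \(v=e_1\), for which \(\bar v=\frac27\) and
\(|v^\circ|^2=\frac{10}7\). All but three terms of \eqref{eq:S} contain
\(x_1^{\pm1}\). Hence \(S''(e_1,e_1)=7\lambda-C_*\), where
\[
 C_*=\frac1{2x_0}+\frac1{x_2}+\frac1{x_3}<3.013
\]
by \eqref{eq:bounds}. The Rayleigh quotient of \(v^\circ\) is
\[
 -54+\frac{42C_*}{5\lambda}<-54+\frac{42\cdot3.013}{5\cdot0.563}<-9.
\]
The min-max principle completes the proof.
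\end{proof}

Put
\[
 \omega=\sqrt{-\mu_0-9},\qquad\nu=-3+i\omega,\qquad
 \gamma_n=-3+\sqrt{9+\mu_n}>0\quad(n=1,2).
\]
Choose linear coordinates \((z,f,\alpha)\in\C\times\R^2\times\R^2\) for
\(U=(y-P,p)\) in which the linear part of \(X\) is
\begin{equation}\label{eq:modes}
 z'=\nu z,\qquad f_n'=-(6+\gamma_n)f_n,\qquad\alpha_n'=\gamma_n\alpha_n.
\end{equation}
Write \(\xi=(z,f)\). The local stable manifold \(W\) is an analytic graph
\(\alpha=\psi(\xi)=O(|\xi|^2)\). We use \(\xi\) and \(a=\alpha-\psi(\xi)\) as
coordinates on the box
\[
 \mathcal B=\{|\xi|\le\delta,\ |a|\le\delta\}.
\]
Here \(\delta>0\) is a fixed small number, subject to finitely many conditions
which depend only on \eqref{eq:reduced} and \(s_0\). In particular, \(N>s_0\) on
\(\mathcal B\), the flow enters through \(|\xi|=\delta\), and \(|a|\) grows
exponentially wherever it is nonzero.

\subsection{The degree of the threshold}

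Let \(\Xi(c,\eta)\) be the state \((y,p)\) of the Ricci-flat solution with
parameter \(c\) at the time \(\eta=\log R\).

\begin{proposition}\label{prop:degree}
The sets \(Z_P\) and \(Z_{\bar P}\) are compact. For large \(T\), the set \(Z_P\)
is the zero set of the analytic map
\[
 a(c):=a\bigl(\Xi(c,T)\bigr)
\]
in a neighborhood of \(Z_P\), and likewise for \(Z_{\bar P}\). At least one of
the two resulting local degrees is nonzero.
\end{proposition}

\begin{proof}
The unstable manifold meets the face \(|a|=\delta\) in a circle \(\mathcal O\),
parametrized by \(a\). A trajectory in \(\mathcal B\) with \(a\neq0\) leaves
transversally through this face. As the initial value of \(a\) tends to zero,
the exit time tends to infinity, and so the exit point approaches
\(\mathcal O\). On \(\mathcal O\) we have \(N<s(P)\). By
Lemma~\ref{lem:converge}, every trajectory passing sufficiently close to
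\(\mathcal O\) stops.

Let \(c_0\in Z_P\), and choose a time at which its trajectory lies in the
interior of \(W\cap\mathcal B\). By the preceding paragraph, a nearby parameter
lies in \(Z_P\) if \(a=0\) at that time, and stops otherwise. Thus \(Z_P\) is
open in \(Z\), and so is \(Z_{\bar P}\). Both sets are therefore compact. Since
\(W\cap\mathcal B\) is forward invariant, one time \(T\) works for all of
\(Z_P\), with \(\Xi(c,T)\) in the interior of \(\mathcal B\).

Let \(\cU\) be a small compact neighborhood of \(Z_P\) with smooth boundary.
Flowing to the exit face does not change the winding number of \(a\) along
\(\partial\cU\). The exit points lie in a tubular neighborhood of
\(\mathcal O\), on which \(\Theta\) of the stopping point is continuous and
nonzero. Hence the winding number of \(\Theta\circ\Sigma\) along \(\partial\cU\)
is an integer multiple of \(\deg(a,\cU,0)\). The same holds at \(\bar P\). These
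two winding numbers add up to the one along \(\partial D\), which is \(\pm1\).
\end{proof}

\section{Why the oscillation cannot vanish}

A trajectory in \(W\) could approach the cone along the fast modes \(f_1,f_2\)
alone. Such a threshold would not make the detector oscillate. We show that
thresholds of this kind cannot account for the degree in
Proposition~\ref{prop:degree}.

Let \(\varphi_\eta\) be the flow of \(X\). On \(W\) we have
\(\xi'=\mathcal A_s\xi+O(|\xi|^2)\), where \(\mathcal A_s\) is the stable part of
\eqref{eq:modes}. Variation of constants gives \(|\xi|=O(e^{-3\eta})\), and then
\begin{equation}\label{eq:zeta}
 (z,f,\alpha)\circ\varphi_\eta=(e^{\nu\eta}\zeta,0,0)+O(e^{-6\eta})
\end{equation}
for a complex-valued function \(\zeta\) of \(\xi\). The estimate holds uniformly
on a complexified ball. Hence \(\zeta\) is real analytic, and \eqref{eq:zeta} may
be differentiated in \(\xi\). Moreover \(X\zeta=\nu\zeta\) on \(W\). We extend
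\(\zeta\) to \(\mathcal B\) independently of \(a\), and write
\(\zeta(c)=\zeta(\Xi(c,T))\). On \(Z_P\), this is the amplitude of the
oscillation.

\begin{lemma}[Amplitude identity]\label{lem:identity}
Near \(Z_P\) there are an analytic map \(\mathsf n\) to \(\R^2\) and analytic
one-forms \(\vartheta_1,\vartheta_2\) such that
\begin{equation}\label{eq:identity}
 \omega\Re(\bar\zeta\,d\zeta)+3\Im(\bar\zeta\,d\zeta)+\mathsf n\cdot da
 =a_1\vartheta_1+a_2\vartheta_2.
\end{equation}
At points of \(Z_P\) where \(\zeta=0\), we have \(\mathsf n\ne0\).
\end{lemma}

\begin{proof}
With \(\mathcal H=42\sqrt N\), the field \(X\) is
\[
 y'=\nabla_p\mathcal H,\qquad p'=-\nabla_y\mathcal H-6p.
\]
The standard symplectic form \(\Omega\) on \(\mathbb E\times\mathbb E\) thus
satisfies \(\varphi_\eta^*\Omega=e^{-6\eta}\Omega\). Consequently
\(e^{6\eta}\Omega(\partial_\eta\Xi,\partial_{c_n}\Xi)\) is independent of \(\eta\).

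We evaluate this quantity at the singular orbit. By Lemma~\ref{lem:germs},
\(r=R^{7/2}\) is an analytic coordinate comparable to \(t\). The vector \(y\) is
a constant vector times \(\log r\) plus an analytic function of \((r,c)\), and
\(p\) is \(r^{-5/7}\) times such a function. Since \(e^{6\eta}=r^{12/7}\), the
quantity is \(O(r)\), and so it vanishes. Therefore
\begin{equation}\label{eq:lagrangian}
 \text{the map }c\mapsto\Xi(c,T)\text{ pulls }\iota_X\Omega\text{ back to zero.}
\end{equation}

Next let \(\eta\to\infty\) in \(\Omega|_W=e^{6\eta}\varphi_\eta^*\Omega|_W\). By
\eqref{eq:zeta},
\[
 \Omega|_W=\kappa\,d\Re\zeta\wedge d\Im\zeta.
\]
Here \(\kappa\ne0\), because \(\Omega\) is nondegenerate on the \(z\)-plane. Using
\(X\zeta=\nu\zeta\), we obtain
\[
 \iota_X\Omega|_W=\kappa\Im(\bar\nu\bar\zeta\,d\zeta)
 =-\kappa\bigl(\omega\Re(\bar\zeta\,d\zeta)+3\Im(\bar\zeta\,d\zeta)\bigr).
\]
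An analytic one-form which restricts to zero on \(W=\{a=0\}\) is a combination
of \(da_1,da_2\) plus multiples of \(a_1,a_2\). So on \(\mathcal B\),
\[
 -\kappa^{-1}\iota_X\Omega
 =\omega\Re(\bar\zeta\,d\zeta)+3\Im(\bar\zeta\,d\zeta)
  +\mathsf n\cdot da-a_1\vartheta_1-a_2\vartheta_2.
\]
Pulling back and using \eqref{eq:lagrangian} gives \eqref{eq:identity}. Where
\(a=0\) and \(\zeta=0\), the right side of the last formula is
\(\mathsf n\cdot da\). The left side is nonzero at \(\Xi(c,T)\), because this
point is not an equilibrium.
\end{proof}

The first term in \eqref{eq:identity} is \(\frac\omega2d|\zeta|^2\). Its sign
prevents \(a\) from pointing in the direction \(\mathsf n\) near a threshold of
zero amplitude.

\begin{proposition}[An oscillating threshold]\label{prop:amplitude}
For each cap there is a compact parameter domain \(\cU\), near \(Z_P\) or near
\(Z_{\bar P}\), such that \(a\ne0\) on \(\partial\cU\), \(\deg(a,\cU,0)\ne0\), and
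\(\zeta\) is nowhere zero and has a continuous logarithm on \(\cU\).
\end{proposition}

\begin{proof}
Suppose, for notation, that the degree at \(Z_P\) is nonzero. Put
\(Z_0=Z_P\cap\{\zeta=0\}\), and consider the semianalytic set
\[
 \mathcal S=\{c:\ \det(a,\mathsf n)=0,\ \ a\cdot\mathsf n\ge0,\ \ (a,\zeta)\ne0\}.
\]
We claim that \(Z_0\) does not meet the closure of \(\mathcal S\). Otherwise the
curve selection lemma \cite{Loj} gives an analytic arc \(c(r)\) with
\(c(0)\in Z_0\) and \(c(r)\in\mathcal S\) for small \(r>0\). Along this arc
\(a=h\,\mathsf n\), with \(h\) analytic, \(h(0)=0\), and \(h\ge0\) for \(r>0\).
Write
\[
 \zeta=\zeta_0r^{l}(1+O(r)),\qquad h=h_0r^{n}(1+O(r)),\qquad l,n\ge1,
\]
where a leading coefficient is zero if the function vanishes identically. Then
\(h_0\ge0\) and \((\zeta_0,h_0)\ne0\). On the arc, \eqref{eq:identity} becomes
\[
 \omega l|\zeta_0|^2r^{2l-1}\bigl(1+O(r)\bigr)
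 +nh_0|\mathsf n(c(0))|^2r^{n-1}\bigl(1+O(r)\bigr)=0.
\]
For small \(r>0\), both terms are nonnegative and at least one is positive. This
contradiction proves the claim.

Since \(Z_P\setminus Z_0\subset\mathcal S\), the set \(Z_0\) is open and closed in
\(Z_P\). Take a small compact neighborhood of \(Z_0\) which is disjoint from
\(\mathcal S\) and on which \(\mathsf n\ne0\). The linear homotopy from \(a\) to
\(-\mathsf n\) has no zero on its boundary. So the degree of \(a\) at \(Z_0\) is
zero.

A compact real analytic set is a finite union of connected analytic
submanifolds \cite{Loj}. In particular it has finitely many components, and
some component \(Z_*\) of \(Z_P\setminus Z_0\) has nonzero degree. On each of the
submanifolds in \(Z_*\), \eqref{eq:identity} reduces to
\(\omega\,d\log|\zeta|+3\,d\arg\zeta=0\). The continuous function
\(\zeta|\zeta|^{-1+i\omega/3}\) thus takes finitely many values on \(Z_*\), and is
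constant. Hence \(\zeta\) has a continuous logarithm on \(Z_*\), and so on a small
neighborhood \(\cU\) of \(Z_*\).
\end{proof}

The exchange \(x_1\leftrightarrow x_2\) preserves the germs at the cap \(+\),
replacing \(c_1\) by \(-c_1\). We may therefore assume that the domains \(\cU_-\)
and \(\cU_+\) for the two caps belong to the same critical point. From now on we
call this point \(P\).

\section{Transport to the orbit of maximal volume}

We return to \(\Lambda>0\). By \eqref{eq:reduced}, \(k\) decreases, and we use the
time \(\tau\) defined by \(k=-\tanh\tau\). Then
\[
 \frac{d\tau}{d\eta}=1+\frac{|p|^2}{7N},
\]
and the detector is evaluated at \(\tau=0\). The equation for \(U=(y-P,p)\) has
the solution \(U=0\), with linearization \eqref{eq:linear}. As
\(\tau\to-\infty\), its right side converges to
\(\widehat X=X/(1+|p|^2/7N)\) at the rate \(e^{2\tau}\).

Apply Levinson's theorem \cite[Chapter~3, Theorem~8.1]{CL} in each
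eigendirection of \(\mathcal M\). The linearized system has a fundamental matrix
\(G(\tau)e^{\tau\mathcal A}\), where \(\mathcal A\) is the matrix of
\eqref{eq:modes}, \(G\) consists of three invertible \(2\times2\) blocks, and
\(G(\tau)\to I\) as \(\tau\to-\infty\). Thus \(\widetilde U=G^{-1}U\) satisfies
\begin{equation}\label{eq:conjugated}
 \frac{d\widetilde U}{d\tau}=\mathcal A\widetilde U+\mathcal N(\tau,\widetilde U),
 \qquad\mathcal N(\tau,0)=0,\qquad
 |D_{\widetilde U}\mathcal N|\le C|\widetilde U|,
\end{equation}
uniformly for \(\tau\le0\). From now on \(\xi=(z,f)\) and \(\alpha\) denote the
components of \(\widetilde U\).

The field \(\widehat X\) has the same stable manifold as \(X\). Its amplitude,
defined as in \eqref{eq:zeta}, is
\begin{equation}\label{eq:zetahat}
 \widehat\zeta=\zeta\exp\Bigl(-\nu\int_0^\infty\frac{|p|^2}{7N}\,d\eta\Bigr),
\end{equation}
where the integral is taken along the trajectory in \(W\). In particular,
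\(\widehat\zeta\) has a continuous logarithm wherever \(\zeta\) does.

\begin{lemma}[Uniform transport]\label{lem:transport}
For \(\ell>0\), \(|\xi^0|\le\delta\) and \(\beta\in\R^2\) with
\(|\beta|\le\delta\), there is a solution of \eqref{eq:conjugated} on
\([-\ell,0]\), depending continuously on these data, such that
\[
 \xi(-\ell)=\xi^0,\qquad\alpha(0)=e^{-3\ell}\beta,\qquad
 |\widetilde U(\tau)|\le4\delta e^{-3(\tau+\ell)}.
\]
As \(\ell\to\infty\), uniformly in \(\xi^0\) and \(\beta\),
\begin{equation}\label{eq:transport}
 \alpha(-\ell)=\psi(\xi^0)+o(1),\qquad
 z(0)=e^{\nu\ell}\bigl(\widehat\zeta(\xi^0)+o(1)\bigr),\qquad
 f(0)=O(e^{-6\ell}).
\end{equation}
\end{lemma}

\begin{proof}
With subscripts for the stable and unstable parts, we solve
\begin{align*}
 \xi(\tau)&=e^{(\tau+\ell)\mathcal A_s}\xi^0
  +\int_{-\ell}^\tau e^{(\tau-r)\mathcal A_s}\mathcal N_s\,dr,\\
 \alpha(\tau)&=e^{\tau\mathcal A_u}e^{-3\ell}\beta
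  -\int_\tau^0e^{(\tau-r)\mathcal A_u}\mathcal N_u\,dr.
\end{align*}
Use the norm \(\sup e^{3(\tau+\ell)}|\widetilde U(\tau)|\). Each of the two free
terms has norm at most \(\delta\). On the ball of radius \(4\delta\) we have
\(|\mathcal N|\le C\delta^2e^{-6(r+\ell)}\). The integrals therefore have norm
\(O(\delta^2)\) and Lipschitz constant \(O(\delta)\), independently of \(\ell\).
For small \(\delta\), the contraction principle gives the solution and its
continuous dependence. The bound for \(f(0)\) follows from \(6+\gamma_n>6\).

Now let \(\ell\to\infty\) along any sequence of data for which \(\xi^0\)
converges. The translates \(\widetilde U(\cdot-\ell)\) subconverge locally
uniformly to a decaying trajectory of \(\widehat X\). This is the trajectory in
\(W\) with the limiting value of \(\xi^0\), which proves the first assertion in
\eqref{eq:transport}. Finally,
\[
 e^{-\nu\ell}z(0)=z(-\ell)+\int_0^\ell e^{-\nu r}
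 \mathcal N_z\bigl(r-\ell,\widetilde U(r-\ell)\bigr)\,dr.
\]
The integrand is \(O(e^{-3r})\). By dominated convergence, the right side tends
to the amplitude of the limiting trajectory.
\end{proof}

We also need to know that the detector sees the modes \(\alpha_n\). The
corresponding solution \(Y_n\sim e^{\gamma_n\tau}\) of \eqref{eq:linear}
satisfies
\[
 \bigl(\cosh^{-6}\!\tau\;Y_n'\bigr)'=\mu_n\cosh^{-6}\!\tau\;Y_n.
\]
Both \(Y_n\) and \(Y_n'\) are positive near \(-\infty\), and \(\mu_n>0\).
Consequently
\begin{equation}\label{eq:positive}
 Y_n(0)>0,\qquad Y_n'(0)>0.
\end{equation}

\section{Closing the metric: opposite spirals}\label{sec:closing}

Fix one cap and let \(c\in\cU\). Take the germ with \(\Lambda=b^2\), and multiply
its metric by \(b^2\) to obtain \(\Lambda=1\). On the orbit where \(R=be^T\), its
state is \(\Xi(c,T)+O(b^2)\), and \(1-k^2=b^2e^{2T}/N\). Let \(\tau=-\ell\) on this
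orbit. By the implicit function theorem, we may use \(c\in\cU\) and large \(\ell\)
as parameters, and then
\begin{equation}\label{eq:scale}
 C^{-1}e^{-\ell}\le b\le Ce^{-\ell}.
\end{equation}
Write \((\xi^{\rm in},\alpha^{\rm in})(c,\ell)\) for the value of
\(\widetilde U\) on this orbit. As \(\ell\to\infty\), it converges uniformly to
the coordinates of \(\Xi(c,T)\).

\begin{proposition}[Closing]\label{prop:closing}
For every sufficiently large integer \(j\), the detector \(\mathcal F\) has a zero
with \(c_\pm\in\cU_\pm\) and
\[
 \ell_\pm=\frac{\pi j}\omega+O(1).
\]
As \(j\to\infty\), the distance from \(c_\pm\) to the threshold set tends to zero.
\end{proposition}

\begin{proof}
For each cap, apply Lemma~\ref{lem:transport} with
\(\xi^0=\xi^{\rm in}(c_\pm,\ell_\pm)\) and a parameter \(\beta_\pm\). We solve ten
real equations for the ten unknowns \(c_\pm,\beta_\pm,\ell_\pm\). The domain is
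given by \(c_\pm\in\cU_\pm\), \(|\beta_\pm|\le\delta\) and \(|\Delta|\le C_0\),
where
\[
 \Delta=3(\ell_+-\ell_-)+i\bigl(\omega(\ell_-+\ell_+)-2\pi j\bigr)
\]
and \(C_0\) is chosen in Step~2. On this domain \(\ell_\pm=\pi j/\omega+O(1)\).
All terms \(o(1)\) below are continuous and tend to zero uniformly as
\(j\to\infty\).

\emph{Step 1: attach the caps.}
The solution from Lemma~\ref{lem:transport} continues the smooth germ exactly
when \(\alpha^{\rm in}=\alpha(-\ell)\). By \eqref{eq:transport}, these conditions
have the form
\begin{equation}\label{eq:E1}
 a(c_\pm)+o(1)=0.
\end{equation}

\emph{Step 2: match the oscillating mode.}
In the eigendirection of \(\mu_0\), the equation \(\mathcal F=0\) reads
\(z_-(0)=\mathcal Rz_+(0)\). Here \(\mathcal R\) is a fixed real-linear map of
\(\C\), conjugate to \((y,p)\mapsto(y,-p)\). Since \(\mathcal R\) reverses
orientation, there is a continuous map \(\widetilde{\mathcal R}:\C\to\C\) such that
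\[
 \exp\widetilde{\mathcal R}(v)=\mathcal R(\exp v),\qquad
 \sup_v|\widetilde{\mathcal R}(v)-\bar v|<\infty.
\]
By Proposition~\ref{prop:amplitude}, \eqref{eq:zetahat} and
\eqref{eq:transport}, there are continuous logarithms
\(\log z_\pm(0)=\nu\ell_\pm+O(1)\). We impose
\[
 \log z_-(0)-\widetilde{\mathcal R}\bigl(\log z_+(0)\bigr)-2\pi ij=0,
\]
which implies the required matching. This equation has the form
\begin{equation}\label{eq:E2}
 \Delta+O(1)=0.
\end{equation}
The bound for the remainder is uniform in all sufficiently large \(\ell_\pm\).
Choose \(C_0\) greater than this bound.

\emph{Step 3: match the nonoscillating modes.}
In the eigendirection of \(\mu_n\), \(n=1,2\), the value of \(U\) at \(\tau=0\) is,
up to a fixed nonzero factor,
\[
 e^{-3\ell}\Bigl[\beta_n\bigl(Y_n(0),\sqrt{s(P)}\,Y_n'(0)\bigr)+o(1)\Bigr].
\]
By \eqref{eq:positive}, the remaining components of \(\mathcal F=0\) become
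\[
 \beta_--e^{3(\ell_--\ell_+)}\beta_+=o(1),\qquad
 \beta_-+e^{3(\ell_--\ell_+)}\beta_+=o(1).
\]
As \(\ell_--\ell_+\) is bounded, they are equivalent to equations of the form
\begin{equation}\label{eq:E3}
 \beta_\pm+o(1)=0.
\end{equation}

For large \(j\), deform the remainders in \eqref{eq:E1}--\eqref{eq:E3} linearly
to zero. No zero occurs on the boundary of the domain during this deformation.
The resulting product map
\[
 \bigl(a(c_-),\,a(c_+),\,\Delta,\,\beta_-,\,\beta_+\bigr)
\]
has degree \(\pm\deg(a,\cU_-,0)\deg(a,\cU_+,0)\ne0\). Hence the original
equations have a solution. The last assertion follows from \eqref{eq:E1}.
\end{proof}

As explained after \eqref{eq:detector}, each of these zeros gives a smooth
invariant metric \(g_j\) on \(SU(3)\) with \(\Ric(g_j)=7g_j\).

\section{Geometry of the sequence}

Each \(g_j\) consists of two small cores \(\{R\le b_\pm e^T\}\), one around each
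singular orbit, and the region covered by Lemma~\ref{lem:transport}. By
\eqref{eq:scale} and Proposition~\ref{prop:closing}, both scales \(b_\pm\) are
comparable to \(e^{-\pi j/\omega}\). Let \(\bar g\) be the metric on
\(SU(3)/SO(2)\) of shape \(P\) with \(\Ric(\bar g)=6\bar g\).

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{The Ricci-flat limits.}
Along a subsequence, \(c_\pm\) converges to a threshold parameter. By
Lemma~\ref{lem:germs} and continuous dependence, \(b_\pm^{-2}g_j\) converges
smoothly on compact subsets of the vector bundle over the singular orbit to the
corresponding Ricci-flat metric. For this metric \(y\to P\), \(p\to0\) and
\(\dot R\to\sqrt{s(P)}\). It is therefore complete and asymptotic to
\(dt^2+t^2\bar g\). It is not flat, since \(SU(3)/SO(2)\) has second Betti number
one and so carries no metric of constant positive curvature.

\emph{The curvature scale.}
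Every subsequence has a further subsequence with such a nonflat limit. This
gives the lower bound for \(\max|\Rm(g_j)|\). On the cores, the metrics
\(b_\pm^{-2}g_j\) lie in a compact family. Outside the cores, \(y\), \(R\dot y\)
and \(\dot R\) are bounded, and by \eqref{eq:einstein} so are \(R^2\ddot y\) and
\(R\ddot R\). The Gauss, Codazzi and Riccati equations then give
\begin{equation}\label{eq:curvature}
 |\Rm(g_j)|\le CR^{-2}\le Cb_\pm^{-2}
\end{equation}
there. This proves the upper bound.

\emph{The sine cone.}
By Lemma~\ref{lem:transport}, \(U\to0\) on compact \(\tau\)-intervals in both
halves. We have \(R=\sqrt N/\cosh\tau\) and
\(dt=d\eta/\cosh\tau\le d\tau/\cosh\tau\), and the radii of the cores tend to
zero. Thus the distance from the singular orbit converges to
\(t=\int_{-\infty}^\tau dr/\cosh r\), and \(R\to\sqrt{s(P)}\sin t\). The equations
\eqref{eq:einstein} upgrade this to smooth convergence to
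\(dt^2+\sin^2t\,\bar g\) on compact subsets of the regular part.

\emph{Inhomogeneity and multiplicity.}
By \eqref{eq:curvature}, the curvature stays bounded on the orbit of maximal
volume, while its maximum tends to infinity. So \(g_j\) is inhomogeneous for
large \(j\). All \(g_j\) have the same Einstein constant. A subsequence on which
\(\max|\Rm(g_j)|\) increases strictly therefore consists of pairwise
non-homothetic metrics.
\end{proof}

A central element \(g\) acts by \(h\mapsto g^2h\), so the metrics \(g_j\) are
invariant under translation by the center. Moreover, Sections~7 and~8 do not
use that the two caps are different, so they apply to the double of either cap.

\begin{corollary}
Infinitely many pairwise non-homothetic Einstein metrics also exist on
\(PSU(3)\), and on the two \(S^3\)-bundles \(SU(3)\times_KS(\R^3\oplus\R)\) over
\(SU(3)/K\), where \(K=SO(3)\) or \(K=SU(2)\) acts on \(\R^3\) by its adjoint
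representation.
\end{corollary}

\end{document}
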